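# Big Cohen–Macaulay algebras from Hodge theory, and tight closure inside continuous closure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a canonical big Cohen–Macaulay algebra on every complex variety, using variations of mixed Hodge structure. This proves the existence and weak functoriality of big Cohen–Macaulay algebras for complex varieties without reduction modulo $p$. The associated closure operation has the main properties of tight closure, commutes with localization, and detects klt singularities. We also prove that on a normal affine variety this closure, tight closure and solid closure all lie in the continuous closure, for every ideal. This answers a question of Brenner and Steinbuch.

## 1. Introduction

An *affine domain* is a domain of finite type over $\mathbb C$, and homomorphisms of affine domains are $\mathbb C$-linear. Varieties are irreducible and quasi-projective. An algebra $B$ over an affine domain $R$ is *big Cohen–Macaulay* if, for every prime $\mathfrak p$, we have $\mathfrak pB_{\mathfrak p}\ne B_{\mathfrak p}$ and every system of parameters of $R_{\mathfrak p}$ is a regular sequence on $B_{\mathfrak p}$. We write $R^+$ for the integral closure of $R$ in an algebraic closure of its fraction field.

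### Previous results

Tight closure $I^*$ in characteristic zero is defined by reduction modulo $p$. Brenner and Steinbuch [BS] compared it with an intrinsically complex notion, the continuous closure
$$I^{\rm cont}=I\cdot C^0(X(\mathbb C))\cap R,\qquad X=\operatorname{Spec}R.$$
They proved $I^*\subseteq I^{\rm cont}$ for $R$ normal and $I$ primary to a maximal ideal. They asked whether this holds for all ideals, and whether a class of continuous functions can define a tight closure theory.

Behind the second question is an older problem: to construct, within characteristic zero, the big Cohen–Macaulay algebras that underlie tight closure. Hochster and Huneke proved that $R^+$ is big Cohen–Macaulay in characteristic $p$, and deduced existence and weak functoriality in characteristic zero [HH1, HH2]. Schoutens [Sc] constructed such algebras over $\mathbb C$ as ultraproducts of rings $R_p^+$. André [An] and Bhatt [Bh3] treated mixed characteristic. As recorded in the introduction of [EMRS], every known construction in characteristic zero passes through positive or mixed characteristic.

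Characteristic zero methods have given Cohen–Macaulay *complexes*, namely $R\Gamma(Y,\mathcal O_Y)$ for a resolution $Y\to X$ (Roberts [Ro]). Epstein, McDonald, R.G. and Schwede [EMRS] used resolutions to define several operations on ideals, including
$$I^{\rm Hir}=\ker\big(R\to H^0(R/I\otimes^LR\Gamma(Y,\mathcal O_Y))\big),\qquad I^{\rm calt}=\bigcap_{Y'}\big(I\,\Gamma(\omega_{Y'}):_R\Gamma(\omega_{Y'})\big),$$
where $Y'$ runs over the smooth alterations of $X$. The first commutes with localization but detects rational rather than klt singularities. The second detects klt singularities but is not known to commute with localization.

### New results

In §3 we attach to each affine domain $R$ an algebra $B(R)$, without making any choices. We put $B^+(R)=\varinjlim B(R')$, where $R'$ runs over the finite extensions of $R$ in $R^+$.

**Theorem A.**

1. $B(R)$ and $B^+(R)$ are big Cohen–Macaulay $R$-algebras.
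2. $B$ is a functor for injective homomorphisms, and $B(R_h)=B(R)_h$. Thus every complex variety carries a canonical quasi-coherent sheaf of big Cohen–Macaulay algebras.
3. Every homomorphism $R\to S$ of affine domains extends to a ring homomorphism $B^+(R)\to B^+(S)$.

The proof takes place entirely in characteristic zero. It also gives such a proof of existence for all Noetherian local $\mathbb Q$-algebras (Corollary 5.2).

Define the *Hodge closure* of an ideal by $I^{\rm Hdg}=IB(R)\cap R$.

**Theorem B.**

1. $(IR_h)^{\rm Hdg}=I^{\rm Hdg}R_h$. For every $R\to S$ we have $I^{\rm Hdg}S\subseteq(IS)^{\rm Hdg}$. For a finite extension, $(IS)^{\rm Hdg}\cap R=I^{\rm Hdg}$.
2. If $(x_1,\dots,x_{k+1})$ has height $k+1$, then $(x_1,\dots,x_k)^{\rm Hdg}:x_{k+1}=(x_1,\dots,x_k)^{\rm Hdg}$.
3. $I^{\rm Hir}\subseteq I^{\rm Hdg}\subseteq I^{\rm calt}$. Consequently Hodge closure equals tight closure for parameter ideals, and $\overline{I^{n+k-1}}\subseteq(I^k)^{\rm Hdg}$ if $I$ has $n$ generators.
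4. If $R$ is of klt type, for example regular, then all ideals are Hodge closed. The converse holds if $R$ is normal and $\mathbb Q$-Gorenstein.

Let $I^{\rm sol}$ denote Hochster's solid closure [Ho2].

**Theorem C.** For every ideal $I$ of a normal affine domain,
$$I^*+I^{\rm Hdg}\subseteq I^{\rm sol}\subseteq I^{\rm cont}.$$

This answers the first question above. Since continuous closure lies in axes closure, it also answers, over $\mathbb C$, the question in [BS] whether solid closure lies in axes closure. Theorem B supplies a tight closure theory intrinsic to complex geometry, but we do not claim that a class of continuous functions defines it. We also leave open whether $I^{\rm Hdg}=I^*$ in general.

### The idea

Finite covers correspond to local systems with finite monodromy. In characteristic zero these are semisimple, and the resulting trace splittings prevent $R^+$ from killing cohomology. We replace them by variations of *mixed* Hodge structure, which have enough nonsplit extensions.

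The strategy of killing cohomology in a direct limit comes from [HH1, HL]. The use of perversity to obtain depth follows [Bh3]. The induction in §4 combines ideas from Nori's effacement theorem for constructible sheaves [No] and Bhatt's curve fibration argument [Bh2]. In §8 we use Glaeser refinement and Michael's theorem, as Fefferman and Kollár do in [FK].

## 2. Input from Hodge theory

A *variation* $\mathbb V$ on a smooth variety $U$ is an admissible graded-polarizable variation of mixed $\mathbb Q$-Hodge structure. Its local monodromies are quasi-unipotent. Let $\mathcal V$ be its algebraic vector bundle, with Hodge filtration $F$.

Call $\mathbb V$ *effective* if $F^0\mathcal V=\mathcal V$. Then all Hodge types $(p,q)$ have $p,q\ge0$, so $W_{-1}\mathbb V=0$. Effectivity is preserved by subquotients, extensions, tensor products and pullbacks.

A *model* of a morphism $a:U\to X$ is a smooth variety $Y\supseteq U$, with $Y\setminus U$ a simple normal crossing divisor, together with a projective morphism $\pi:Y\to X$ extending $a$. Models exist by Hironaka's theorem.

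We use the following standard results.

**(H1)** ([Sa2, Theorem 3.27 and §4].) Variations on $U$ form an abelian category on which $W_k$ and $\mathrm{Gr}_F^p$ are exact. Pure variations are semisimple.

The derived categories $D^b\mathrm{MHM}$ of mixed Hodge modules have adjoint functors $f^*,f_*$ lifting the derived functors on constructible complexes. Variations are the objects of $D^b\mathrm{MHM}(U)$ whose underlying complex is a local system in degree $0$. If an object has locally constant cohomology sheaves, these are variations, and the truncation triangles exist functorially in $D^b\mathrm{MHM}(U)$. If $j$ is an affine open immersion, then $j_*\mathbb V[\dim U]$ is a single mixed Hodge module.

**(H2)** On a model $Y$, let $\mathcal V_Y$ be Deligne's extension of $\mathcal V$ with residue eigenvalues in $[0,1)$, with the induced filtration $F$. For effective $\mathbb V$ put
$$E_Y(\mathbb V)=\mathcal V_Y/F^1\mathcal V_Y .$$
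This is a vector bundle, the functor $E_Y$ is exact, and $E_Y(\mathbb Q)=\mathcal O_Y$. For unipotent monodromy this follows from [Ka, Proposition 1.11.3] and the semisimplicity of $\mathrm{Gr}^W$. The general case follows by taking invariants on local Kummer covers.

The sections of $\mathcal V_Y$ are those of at most logarithmic growth in flat frames. Hence the evident maps on open parts extend to
$$E_Y(\mathbb V)\otimes E_Y(\mathbb V')\to E_Y(\mathbb V\otimes\mathbb V'),\qquad g^*E_Y(\mathbb V)\to E_{Y'}(g^*\mathbb V)$$
for any morphism of pairs $g:(Y',U')\to(Y,U)$.

**(H3)** ([Sa1, §§2.3, 2.4, 3.2.6], [Sa2].) On any variety $X$ there is a triangulated functor
$$G_X=\mathrm{Gr}^F_0\mathrm{DR}:D^b\mathrm{MHM}(X)\to D^b_{\rm coh}(X).$$
It commutes with open restriction, proper direct image and duality. It takes a single mixed Hodge module to a complex in degrees $\le0$.

**(H4)** ([Sa2, 3.11].) For $j:U\hookrightarrow Y$ as above, the filtered de Rham complex of $j_*\mathbb V$ is the logarithmic de Rham complex of $\mathcal V_Y$. Its $p$-th graded piece, starting in degree $0$, is
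$$\mathrm{Gr}_F^p\mathcal V_Y\to\Omega^1_Y(\log)\otimes\mathrm{Gr}_F^{p-1}\mathcal V_Y\to\cdots .$$

For effective $\mathbb V$, this piece vanishes for $p<0$ and equals $E_Y(\mathbb V)$ for $p=0$. Therefore the mixed Hodge structures $H^i(U,\mathbb V)$ are effective, and for every model of $a:U\to X$,
$$G_X(a_*\mathbb V)\cong R\pi_*E_Y(\mathbb V).\tag{1}$$

One further input, on nearby cycles, is stated in §6.

## 3. The construction

For a variety $X$, let $\mathcal E(X)$ be the following category. An object is a pair $(U,\mathbb V)$, where $j:U\hookrightarrow X$ is a smooth dense affine open subset and $\mathbb V$ is an effective variation on $U$. A morphism $(U,\mathbb V)\to(U',\mathbb V')$ consists of an inclusion $U'\subseteq U$ and a map $\mathbb V|_{U'}\to\mathbb V'$. We call it an *embedding* if this map is injective. Shrinking $U$ is an embedding.

The formula
$$D_X(U,\mathbb V)=G_X(j_*\mathbb V)$$
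defines a functor on $\mathcal E(X)$. If $X=\operatorname{Spec}R$, we regard its values as complexes of $R$-modules and put
$$M(U,\mathbb V)=H^0D_X(U,\mathbb V)=\Gamma(Y,E_Y(\mathbb V)).$$
This is a finitely generated $R$-submodule of the generic fibre of $\mathcal V/F^1\mathcal V$. By (1), it does not depend on the model $Y$.

An object is *pointed* if it is equipped with an isomorphism $\mathbb Q_U\cong W_0\mathbb V$. Let $\mathcal P(X)$ be the category of pointed objects and morphisms respecting these isomorphisms. Each pointed object has a distinguished section $1\in M(U,\mathbb V)$.

**Lemma 3.1.** The category $\mathcal P(X)$ is filtered. Any embedding of a pointed object into an object of $\mathcal E(X)$ becomes a pointed morphism after composition with a quotient map.

*Proof.* On a common open set, two pointed variations map to their pushout over $\mathbb Q$. Two pointed morphisms $\alpha,\beta$ are equalized by the cokernel of $\alpha-\beta$. Both targets are pointed because $W_0$ is exact.

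Given an embedding $\mathbb V\to\mathbb V'$ with $\mathbb V$ pointed, semisimplicity gives $W_0\mathbb V'=\mathbb Q\oplus\mathbb W$. Take the quotient $\mathbb V'/\mathbb W$. ∎

**Definition.** For $X=\operatorname{Spec}R$, set
$$B(R)=\varinjlim_{(U,\mathbb V)\in\mathcal P(X)}M(U,\mathbb V).$$

Write its elements as $[\mathbb V,e]$, and define
$$[\mathbb V,e]\cdot[\mathbb V',e']=[\mathbb V\otimes\mathbb V',e\otimes e'].$$
The tensor product is pointed because all weights are nonnegative, and $e\otimes e'$ is a regular section by (H2). The associativity, symmetry and unit isomorphisms of the tensor product are pointed. So $B(R)$ is a commutative $R$-algebra with unit $[\mathbb Q,1]$.

*Proof of Theorem A(2).* An injection $R\to S$ gives a dominant morphism $g$ of spectra. Choose a smooth dense affine open $U'\subseteq g^{-1}(U)$ and compatible models $Y'\to Y$. By (H2), the rule $[\mathbb V,e]\mapsto[g^*\mathbb V,g^*e]$ defines a ring homomorphism $B(R)\to B(S)$. It is determined at the generic points, so it is independent of the choices and compatible with composition.

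The objects with $U\subseteq\operatorname{Spec}R_h$ are cofinal in $\mathcal P(X)$, and $G_X$ commutes with open restriction. Hence $B(R_h)=B(R)_h$. ∎

## 4. Killing higher cohomology

The following theorem is the main step.

**Theorem 4.1.** Let $X$ be an affine variety. Every object of $\mathcal E(X)$ has an embedding $(U,\mathbb V)\to(U',\mathbb V')$ such that
$$H^iD_X(U,\mathbb V)\to H^iD_X(U',\mathbb V')$$
is zero for all $i>0$.

We first treat a family of curves. Let $S$ be smooth. Call $f:U\to S$ *elementary* if $U=(S\times\mathbb A^1)\setminus Z$, with $Z$ finite étale over $S$, and $f$ has a section $\sigma$.

Such an $f$ is a topological fibre bundle whose fibres are connected affine curves. For a variation $\mathbb V$ on $U$, the sheaves $R^if_*\mathbb V$ are therefore locally constant, commute with base change, and vanish for $i\ne0,1$. They are variations by (H1). If $\mathbb V$ is effective, so are they, by (H4) applied to the fibres.

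**Lemma 4.2.** Let $\mathbb V$ be effective on $U$.

(a) If $f$ is elementary, there is an injection $\mathbb V\to\mathbb V_1$ of effective variations for which $R^1f_*\mathbb V\to R^1f_*\mathbb V_1$ is zero.

(b) Let $f$ be elementary or finite étale, and let $R^0f_*\mathbb V\to\mathbb W$ be an injection of effective variations. There is an injection $\mathbb V\to\mathbb V_2$ of effective variations for which $R^0f_*\mathbb V\to R^0f_*\mathbb V_2$ factors through $\mathbb W$.

*Proof.* (a) Let $\mathbb K$ be a cone of the restriction map $f_*\mathbb V\to\sigma^*\mathbb V$. The map $R^0f_*\mathbb V\to\sigma^*\mathbb V$ is injective because the fibres are connected. So $\mathbb K$ is a variation in degree $0$, and there is an exact sequence
$$0\to R^0f_*\mathbb V\to\sigma^*\mathbb V\to\mathbb K\to R^1f_*\mathbb V\to0 .$$
In particular $\mathbb K$ is effective.

The connecting map $\mathbb K[-1]\to f_*\mathbb V$ is adjoint to a map $f^*\mathbb K[-1]\to\mathbb V$. Let $\mathbb V_1$ be its cone. It is an effective variation, since it is an extension
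$$0\to\mathbb V\to\mathbb V_1\to f^*\mathbb K\to0 .$$
By adjunction, the composite $\mathbb K[-1]\to f_*\mathbb V\to f_*\mathbb V_1$ is zero. Since $\mathbb K\to R^1f_*\mathbb V$ is surjective, (a) follows.

(b) Take the pushout of $f^*R^0f_*\mathbb V\hookrightarrow f^*\mathbb W$ along $f^*R^0f_*\mathbb V\to\mathbb V$. The factorization follows by adjunction. ∎

*Proof of Theorem 4.1.* We use induction on $d=\dim X$. The case $d=0$ is trivial. We may shrink $U$ at any time.

*Step 1: reduction to affine space.* Choose a finite surjection $q:X\to\mathbb A^d$. Shrink so that $U=q^{-1}(U_0)$ is étale over an affine open $U_0$. By (H3),
$$q_*D_X(U,\mathbb V)=D_{\mathbb A^d}(U_0,q_*\mathbb V).$$
Suppose an embedding $(U_0,q_*\mathbb V)\to(U_0',\mathbb W)$ kills higher cohomology. Lemma 4.2(b), applied over $U_0'$, then gives the required embedding of $(U,\mathbb V)$. So assume $X=\mathbb A^d$.

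*Step 2: compactification in one direction.* After shrinking $U$ and changing coordinates, we have $X=S\times\mathbb A^1$ with $S=\mathbb A^{d-1}$, and $Z=X\setminus U$ is a hypersurface finite over $S$. Put $\bar X=S\times\mathbb P^1$ and $\bar D=D_{\bar X}(U,\mathbb V)$. For $i>0$, we claim that both maps
$$H^i(\bar X,\bar D)\to H^0(\bar X,\mathcal H^i\bar D)\to H^0(X,\mathcal H^i\bar D)=H^iD_X(U,\mathbb V)$$
are surjective.

The first is surjective because $\bar X$ is covered by two affine opens, so the hypercohomology spectral sequence has only two columns. For the second, note that $\bar D|_U$ is a vector bundle in degree $0$. Thus $\mathcal H^i\bar D$ is supported on $Z\sqcup(S\times\{\infty\})$. These two sets are disjoint and closed in $\bar X$, since $Z$ is finite over $S$. So every section over $X$ extends by zero.

It now suffices to find an embedding that kills $H^i(\bar X,D_{\bar X}(U,\mathbb V))$ for $i>0$.

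*Step 3: the fibration.* Restrict $U$ over a small dense affine open $k:S_0\hookrightarrow S$. Then the projection $f:U\to S_0$ is elementary, with a constant section. Since $\bar X\to S$ is proper, (H3) gives
$$H^i(\bar X,D_{\bar X}(U,\mathbb V))=H^i(S,G_S(k_*f_*\mathbb V)).$$
The triangle $R^0f_*\mathbb V\to f_*\mathbb V\to R^1f_*\mathbb V[-1]$ yields an exact sequence
$$H^iD_S(S_0,R^0f_*\mathbb V)\to H^i(\bar X,D_{\bar X}(U,\mathbb V))\to H^{i-1}D_S(S_0,R^1f_*\mathbb V).\tag{2}$$
It is natural in $\mathbb V$ and under shrinking $S_0$.

Choose $\mathbb V\to\mathbb V_1$ as in Lemma 4.2(a). It induces zero on the right term of (2). So it carries the middle term into the image of $H^iD_S(S_0,R^0f_*\mathbb V_1)$.

By induction, some embedding $(S_0,R^0f_*\mathbb V_1)\to(S_1,\mathbb W)$ kills the latter groups for all $i>0$. Apply Lemma 4.2(b) over $S_1$ to obtain $\mathbb V_1\to\mathbb V_2$ on $f^{-1}(S_1)$. This map induces zero on the left term of (2). The composite $\mathbb V\to\mathbb V_2$ therefore kills the middle term. ∎

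**Corollary 4.3.** Let $X=\operatorname{Spec}R$. Every pointed object has a pointed morphism $(U,\mathbb V)\to(U',\mathbb V')$ whose induced map on $M$ factors in the derived category of $R$ as
$$M(U,\mathbb V)\to D_X(U,\mathbb V)\to M(U',\mathbb V').$$

*Proof.* By Lemma 3.1 and Theorem 4.1, higher cohomology can be killed by a pointed morphism. Do this $d=\dim X$ times in succession.

By (1), all the complexes $\tau^{>0}D_X$ lie in degrees $[1,d]$. A composite of $d$ maps between such complexes, each zero on cohomology, is zero [Bh1, Lemma 3.2]. Thus $D_X(U,\mathbb V)\to\tau^{>0}D_X(U',\mathbb V')$ vanishes. So the map to $D_X(U',\mathbb V')$ lifts to $M(U',\mathbb V')$. ∎

## 5. The Cohen–Macaulay property

**Lemma 5.1.** Let $X=\operatorname{Spec}R$, let $(U,\mathbb V)\in\mathcal E(X)$, and let $Y$ be a model. Then

(a) $H^i(Y,\omega_Y\otimes E_Y(\mathbb V)^\vee)=0$ for $i>0$;

(b) $H^i_{\mathfrak p}(D_X(U,\mathbb V)_{\mathfrak p})=0$ for all primes $\mathfrak p$ and all $i<\operatorname{ht}\mathfrak p$.

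*Proof.* Let $d=\dim X$. Since $U$ is affine, $j_*\mathbb V[d]$ is a single mixed Hodge module, and so is its dual. By (H3), the Grothendieck dual of $D_X(U,\mathbb V)[d]$ lies in degrees $\le0$.

By (1) and duality for $\pi$, this dual is $R\pi_*(\omega_Y\otimes E_Y(\mathbb V)^\vee)$. It is therefore a module in degree $0$. This proves (a), and local duality gives (b). ∎

*Proof of Theorem A(1).* Write $B=B(R)$. Local cohomology commutes with filtered colimits. So Corollary 4.3 and Lemma 5.1(b) give
$$H^i_{\mathfrak p}(B_{\mathfrak p})=0\qquad\text{for all }\mathfrak p\text{ and all }i<\operatorname{ht}\mathfrak p.\tag{3}$$

Let $x_1,\dots,x_h$ be a system of parameters of $R_{\mathfrak p}$, and put $B_j=B_{\mathfrak p}/(x_1,\dots,x_j)$. We claim that
$$H^i_{\mathfrak q}((B_j)_{\mathfrak q})=0\qquad\text{for }\mathfrak q\subseteq\mathfrak p,\ i<\operatorname{ht}\mathfrak q-j .$$
For $j=0$ this is (3). If it holds for some $j<h$, every associated prime of $B_j$ has height at most $j$. Such a prime contains $x_1,\dots,x_j$, so it cannot contain $x_{j+1}$. Thus $x_{j+1}$ is a nonzerodivisor on $B_j$, and the long exact sequence proves the claim for $j+1$.

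It remains to show that $1\notin\mathfrak pB_{\mathfrak p}$. For pointed $\mathbb V$, (H2) gives an exact sequence of vector bundles
$$0\to\mathcal O_Y\to E_Y(\mathbb V)\to E_Y(\mathbb V/W_0\mathbb V)\to0.\tag{4}$$
So the section $1$ vanishes nowhere on $Y$. But elements of $\mathfrak pM(U,\mathbb V)_{\mathfrak p}$ vanish on the nonempty fibre of $Y$ over $\mathfrak p$. Hence $1\notin\mathfrak pB_{\mathfrak p}$.

If $R'$ is a finite domain extension of $R$, all primes of $R'$ over $\mathfrak p$ have the same height as $\mathfrak p$. Thus $B(R')$ is big Cohen–Macaulay over $R$. The property passes to the filtered colimit of algebras $B^+(R)$. ∎

The next statement is known from [HH1]. The proof given here stays in characteristic zero.

**Corollary 5.2.** Every Noetherian local ring $R\supseteq\mathbb Q$ has an algebra on which every system of parameters is a regular sequence.

*Proof.* Complete $R$ and divide by a minimal prime of maximal dimension. Then $R$ is a finite extension of some $A=K[[z_1,\dots,z_d]]$. By Popescu's theorem [Po], $A$ is a directed colimit of smooth $\mathbb Q[z]$-algebras $A_i$. For large $i$, the ring $R$ descends to finite $A_i$-algebras $R_i$, with $\operatorname{Spec}R_i\to\operatorname{Spec}A_i$ surjective and $R=\varinjlim R_i$.

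Choose a closed point of $V(z)$ in $\operatorname{Spec}(A_i\otimes_{\mathbb Q}\mathbb C)$. Choose an irreducible component of $\operatorname{Spec}(R_i\otimes_{\mathbb Q}\mathbb C)$ mapping onto the component through that point. At a point above it, $z$ is part of a system of parameters. Theorem A(1) gives an $R_i$-algebra $C_i$ on which $z$ is a regular sequence.

Then $z$ is a regular sequence on the $R$-algebra $\varinjlim_i\prod_{j\ge i}C_j$. Its $z$-adic completion has the required property by [BH, Corollary 8.5.3]. ∎

## 6. Weak functoriality

We need the standard properties of limit mixed Hodge structures ([SZ], [Ka], [Sa2, §2 and Theorem 3.27]).

**(H5)** Let $\mathbb V$ have unipotent local monodromy along $Y\setminus U$. Let $\Delta$ be a boundary component, and let $\Delta^\circ$ be the complement in $\Delta$ of the other components. Let $t$ be a unit on $U$ with a simple zero along $\Delta$.

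The nearby cycles $\psi\mathbb V=\psi_t\mathbb V$ form a variation on $\Delta^\circ$, with filtered bundle $(\mathcal V_Y,F)|_{\Delta^\circ}$. The logarithm of monodromy is a morphism $N:\psi\mathbb V\to\psi\mathbb V(-1)$. Write $W_q=\psi(W_q\mathbb V)$. The weight filtration $L$ of $\psi\mathbb V$ satisfies
$$NL_k\subseteq L_{k-2},\qquad N^k:\mathrm{Gr}^L_{q+k}\mathrm{Gr}^W_q\xrightarrow{\ \sim\ }\mathrm{Gr}^L_{q-k}\mathrm{Gr}^W_q .$$
The functor $\psi$ is exact and commutes with tensor products. It commutes with pullback along $(Y',\Delta',t')\to(Y,\Delta,t)$ when $t=t'^n$, with $N$ replaced by $nN$.

The connection on $\mathcal V_Y|_\Delta$ is induced by $\nabla-(\operatorname{Res}_\Delta\nabla)\,dt/t$. Its residues are linear combinations of commuting nilpotent operators, hence nilpotent. So $\mathcal V_Y|_\Delta$ is Deligne's extension of $\psi\mathbb V$. If $\mathbb V$ is effective, then so is $\psi\mathbb V$, and
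$$E_\Delta(\psi\mathbb V)=E_Y(\mathbb V)|_\Delta.\tag{5}$$

Nearby cycles need not preserve pointedness, since $L_0$ can be larger than $W_0$. The next lemma corrects this in a way compatible with products. Its decomposition is a special case of a splitting of Kashiwara [Ka].

**Lemma 6.1.** For pointed $\mathbb V$ as in (H5), put
$$\mathbb J(\mathbb V)=\sum_{q>0}N^qW_q,\qquad \operatorname{sp}\mathbb V=\psi\mathbb V/\mathbb J(\mathbb V).$$
Then $\operatorname{sp}$ is a functor to pointed variations. The identity of $\psi\mathbb V\otimes\psi\mathbb V'$ induces a pointed morphism
$$\operatorname{sp}(\mathbb V\otimes\mathbb V')\to\operatorname{sp}\mathbb V\otimes\operatorname{sp}\mathbb V'.$$

*Proof.* Each $N^qW_q$ is the image of a morphism of variations, so $\mathbb J(\mathbb V)$ is a functorial subvariation.

Effectivity gives $L_{-1}=0$. By the symmetry in (H5), $\mathrm{Gr}^W_q$ has $L$-weights in $[0,2q]$. By induction on $q$, we get $W_q\subseteq L_{2q}$. Hence $N^q$ maps $W_q$ into $L_0$ and kills $W_q\cap L_{2q-1}$, which contains $W_{q-1}$.

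Thus $N^qW_q$ is a quotient of $\mathrm{Gr}^L_{2q}\mathrm{Gr}^W_q$. By (H5) it projects isomorphically onto $L_0\mathrm{Gr}^W_q$. Consequently
$$L_0=\bigoplus_{q\ge0}N^qW_q=\mathbb Q\oplus\mathbb J(\mathbb V),$$
and $\operatorname{sp}\mathbb V$ is pointed.

We also have $N^{q+1}W_q=0$. So for $v\in W_a$ and $v'\in W'_b$,
$$N^{a+b}(v\otimes v')=\binom{a+b}{a}N^av\otimes N^bv'.$$
If $a+b>0$, this lies in $\mathbb J(\mathbb V)\otimes\psi\mathbb V'+\psi\mathbb V\otimes\mathbb J(\mathbb V')$. This gives the last assertion. ∎

*Proof of Theorem A(3).* An injection $R\to S$ extends to an injection $R^+\to S^+$, and then Theorem A(2) applies. A surjection is a composite of quotients by height one primes. So assume $S=R/\mathfrak p$ with $\operatorname{ht}\mathfrak p=1$.

Choose a prime $\mathfrak p^+$ of $R^+$ over $\mathfrak p$, and identify $R^+/\mathfrak p^+$ with $S^+$. Choose $0\ne t\in\mathfrak p$ and a compatible system of roots $t^{1/n}\in R^+$.

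Consider the normal finite extensions $R'\subseteq R^+$ for which some $t^{1/n}\in R'$ is a uniformizer at $\mathfrak p'=\mathfrak p^+\cap R'$. They are cofinal. Indeed, if $t$ has order $n$ at $\mathfrak p'$, then adjoining $t^{1/n}$ to the fraction field amounts to adjoining a root of a unit, which is unramified.

Every element of $B^+(R)$ has a representative $[\mathbb V,e]$ over such an $R'$, with $t$ invertible on $U$ and with unipotent local monodromy on a model $Y$. To arrange the last condition, cover an initial model by finitely many charts and adjoin sufficiently divisible roots of the local boundary equations. In this and every larger extension, the local monodromies are products of commuting unipotent powers of the original ones.

Since $R'$ is normal, $Y\to\operatorname{Spec}R'$ is an isomorphism near $\mathfrak p'$. Let $\Delta$ be the strict transform of $V(\mathfrak p')$. It is a boundary component, projective and birational over $\operatorname{Spec}R'/\mathfrak p'$.

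Form $\operatorname{sp}\mathbb V$ using $t^{1/n}$. By (5), $e|_\Delta$ gives a section $\bar e$ of $E_\Delta(\operatorname{sp}\mathbb V)$. After shrinking $\Delta^\circ$ and pulling back to a model dominating $\Delta$, we obtain
$$[\operatorname{sp}\mathbb V,\bar e]\in B(R'/\mathfrak p'),$$
and hence an element of $B^+(S)$.

This element is determined by data near $\mathfrak p'$, so it does not depend on $U$ or $Y$. It is unchanged by pointed morphisms, since $\operatorname{sp}$ is a functor. It is unchanged by enlarging $R'$, by (H5), since rescaling $N$ does not change $\mathbb J$. Any relation between representatives holds at a stage where all the variations involved have unipotent monodromy.

We have therefore defined an additive map $B^+(R)\to B^+(S)$. It is multiplicative by Lemma 6.1. Taking $\mathbb V=\mathbb Q$ shows that it extends $R\to S$. ∎

## 7. Proof of Theorem B

**(1)** The localization statement follows from Theorem A(2).

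Let $R\subseteq S$ be finite, with morphism $q$ of spectra, and let $f\in R\cap(IS)^{\rm Hdg}$. Then $f\cdot1\in IM(U,\mathbb V)$ for some pointed object over $S$. We may assume that $U=q^{-1}(U_0)$ is étale over $U_0$, so that $M(U,\mathbb V)=M(U_0,q_*\mathbb V)$. Apply Lemma 3.1 to the embedding $\mathbb Q\to q_*\mathbb V$. This gives an $R$-linear map $M(U,\mathbb V)\to B(R)$ preserving $1$. Hence $f\in I^{\rm Hdg}$. The reverse inclusion follows from functoriality.

It follows that $I^{\rm Hdg}=IB^+(R)\cap R$. Theorem A(3) now gives $I^{\rm Hdg}S\subseteq(IS)^{\rm Hdg}$ for every homomorphism.

**(2)** By Theorem A(1), applied at each prime, $x_{k+1}$ is a nonzerodivisor on $B(R)/(x_1,\dots,x_k)$.

**(3)** Corollary 4.3 for $\mathbb V=\mathbb Q$ gives a factorization
$$R\to R\Gamma(Y,\mathcal O_Y)\to M\to B(R),\tag{6}$$
where $Y$ is a resolution and $M$ is a finitely generated module. Tensoring with $R/I$ shows that $I^{\rm Hir}\subseteq I^{\rm Hdg}$.

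Now let $f\in I^{\rm Hdg}$, and let $Y'$ be a smooth alteration. Let $R'$ be the normalization of $R$ in its function field. Then $f\cdot1\in IM(U,\mathbb V)$ for some pointed object over $R'$, with model $Y$. By birational invariance, $\Gamma(\omega_Y)=\Gamma(\omega_{Y'})$.

By (4), and Lemma 5.1(a) for $\mathbb V/W_0\mathbb V$, every section $\eta:\mathcal O_Y\to\omega_Y$ extends to a map $E_Y(\mathbb V)\to\omega_Y$. Applying this map gives $f\eta\in I\Gamma(\omega_Y)$. Hence $f\in I^{\rm calt}$.

For parameter ideals, $I^{\rm Hir}$ and $I^{\rm calt}$ both equal the tight closure [EMRS, Theorem C and Introduction]. The inclusion $\overline{I^{n+k-1}}\subseteq(I^k)^{\rm Hir}$ follows from the main theorem of [MMRS].

**(4)** By [EMRS, Theorem D], the de Fernex–Hacon multiplier ideal satisfies $\mathcal J(R)I^{\rm calt}\subseteq I$. If $R$ is of klt type, then $\mathcal J(R)=R$, so all ideals are closed.

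Conversely, suppose that $R$ is normal and $\mathbb Q$-Gorenstein and that all ideals are closed. Fix a maximal ideal $\mathfrak m$. After shrinking around $\mathfrak m$, let $S$ be the index one cover. It is a normal domain, finite over $R$ and étale in codimension one. It has $\omega_S\cong S$ and a unique prime $\mathfrak n$ over $\mathfrak m$.

Take the factorization (6) for $S$:
$$S\to R\Gamma(Y,\mathcal O_Y)\to M\to B(S).$$
By (1), $R/I\to M/IM$ is injective for every ideal $I$. Over a normal Noetherian domain this implies that $R\to M$ is pure [Ho1], and hence split.

Since $\operatorname{Hom}_R(S,R)=S\cdot\operatorname{Tr}$, a splitting has the form $\operatorname{Tr}\circ\mu$ with $\mu:M\to S$ an $S$-linear map. As $\operatorname{Tr}(\mathfrak n)\subseteq\mathfrak m$, we have $\mu(1)\notin\mathfrak n$. So $S\to R\Gamma(Y,\mathcal O_Y)$ splits at $\mathfrak n$.

By Kovács's criterion [Ko], $S$ has rational singularities at $\mathfrak n$. These are canonical because $\omega_S$ is invertible. Hence $R$ is klt at $\mathfrak m$ [KM, 5.20 and 5.24]. ∎

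## 8. Continuous solutions

Let $R$ be a normal affine domain of dimension $d$, and let $X=\operatorname{Spec}R$. For $I=(f_1,\dots,f_r)$ and $f\in R$, the *forcing algebra* is
$$T=R[u_1,\dots,u_r]\big/\big(f-\textstyle\sum u_if_i\big).$$
By [Ho2], $f\in I^{\rm sol}$ if and only if $H^d_{\mathfrak m}(T)\ne0$ for all maximal ideals $\mathfrak m$. The same criterion characterizes tight closure for normal domains of finite type over a finite field [Ho2, Theorem 8.6].

If $f\in I^{\rm Hdg}$, then $T$ maps to $B(R)$, and
$$H^d_{\mathfrak m}(T)\otimes_TB(R)=H^d_{\mathfrak m}(B(R))\ne0.$$
Thus $I^{\rm Hdg}\subseteq I^{\rm sol}$.

The inclusion $I^*\subseteq I^{\rm sol}$ is due to Hochster, and we recall the argument. Suppose $H^d_{\mathfrak m}(T)=0$, and let $z_1,\dots,z_d$ be parameters at $\mathfrak m$. Then
$$h(z_1\cdots z_d)^k\in(z_1^{k+1},\dots,z_d^{k+1})T$$
for some $k$ and some $h\notin\mathfrak m$. This relation survives in almost all reductions modulo $p$. There its Frobenius powers force the top local cohomology to vanish. So $f\notin I^*$.

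The remaining inclusion of Theorem C follows from the next theorem, applied to $A=(-f,f_1,\dots,f_r)$ and $t=(1,u_1,\dots,u_r)$.

**Theorem 8.1.** Let $T$ be a finitely generated $R$-algebra with $H^d_{\mathfrak m}(T)\neq0$ for all maximal ideals $\mathfrak m$ of $R$. Let $A$ be a matrix over $R$, and suppose that $t\in T^n$ satisfies $At=0$ and $t_1=1$. Then there is a continuous map $v:X(\mathbb C)\to\mathbb C^n$ with $Av=0$ and $v_1=1$.

Let $\Omega\supseteq\mathbb C$ be an algebraically closed field. Call an $\Omega$-point $P$ of $\operatorname{Spec}T$, lying over $x\in X(\Omega)$, *solid* if $H^d_{\mathfrak m_x}(T_\Omega)_P\ne0$. By hypothesis there is a solid point over every $x\in X(\mathbb C)$.

The next lemma says that equations satisfied by solid points specialize along arcs.

**Lemma 8.2.** Let $P$ be a solid $\Omega$-point over $x$. Put $V=\Omega[[s]]$, and let $\gamma:R_\Omega\to V$ be an $\Omega$-algebra map with $\gamma(\mathfrak m_x)\subseteq(s)$. Let $\Omega'$ be an algebraic closure of $\Omega((s))$, and let $y\in X(\Omega')$ be the point given by $\gamma$.

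If $g\in T_\Omega\otimes_\Omega V$ vanishes at every solid $\Omega'$-point over $y$, then $g|_{s=0}$ vanishes at $P$.

*Proof.* Write $R,T$ for $R_\Omega,T_\Omega$. Unmarked tensor products are over $\Omega$. Let $O$ be the completion of $R$ at $x$, and let $(O',\mathfrak n)$ be the completion of $R_{\Omega'}$ at $y$. Both are domains, by normality and excellence.

*Step 1: Taylor expansion along the arc.* Let $\mathfrak d$ be the kernel of $R\otimes V\to V$. Each ring $(R\otimes V)/\mathfrak d^k$ is local and finite over $V$, hence complete. So the map to it from $R$ extends to $O$. Compose with the maps to $O'/\mathfrak n^k$ and pass to the limit. This gives an $R$-algebra map $\theta:O\to O'$ whose reduction modulo $\mathfrak n$ has image in $V$.

We claim that $\theta$ is injective. Choose parameters $z_1,\dots,z_d\in R$ at $x$. They define a map to $\mathbb A^d$ that is quasi-finite near $x$. So the elements $w_i=z_i-\gamma(z_i)$ are parameters of $O'$, and $\Omega'[[w]]\subseteq O'$. For $0\ne h\in\Omega[[z]]$, we have
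$$\theta(h)=h(\gamma(z)+w)\in\Omega[[s,w]].$$
This is nonzero, as one sees by setting $s=0$. Since $O$ is a domain finite over $\Omega[[z]]$, the claim follows.

*Step 2: a functional.* Since $H^d_{\mathfrak m_x}(T_P)\ne0$, Matlis duality gives a nonzero $R$-linear map $T_P\to\omega_O$. Embed $\omega_O$ in $O$ to obtain a nonzero map $\varphi:T_P\to O$. Extend $\theta\varphi$ to a nonzero $R_{\Omega'}$-linear map
$$\Phi:T_P\otimes\Omega'\to O'.$$
Let $k$ be the largest integer with $\operatorname{im}\Phi\subseteq\mathfrak n^k$. Let $\bar\Phi$ be the induced map to $\mathfrak n^k/\mathfrak n^{k+1}$. It kills all multiples of $\mathfrak d$.

The $V$-module $\Lambda=\bar\Phi(T_P\otimes V)$ is nonzero. It is also finitely generated. Indeed, the ideal $\varphi(T_P)O$ has finitely many generators, and $O$ acts on $\mathfrak n^k/\mathfrak n^{k+1}$ through $V$.

*Step 3: using the hypothesis.* The module $H^d_{\mathfrak n}(O')$ is faithful, and it is an increasing union of a sequence of cyclic submodules. By Chevalley's lemma it contains an element $\xi$ with $\operatorname{Ann}\xi\subseteq\mathfrak n^{k+1}$. Consider
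$$\xi\otimes1\in H^d_{\mathfrak n}(O')\otimes_{R_{\Omega'}}T_{\Omega'}=H^d_{\mathfrak m_y}(T_{\Omega'}).$$
Every closed point of its support is a solid point over $y$. By the Nullstellensatz, $\xi\otimes g^e=0$ for some $e$.

For any $b\in T_P\otimes\Omega'$, applying the functional $\Phi(b\,\cdot\,)$ gives $\Phi(bg^e)\xi=0$. Hence $\bar\Phi(bg^e)=0$.

So $\Lambda$ is a $V$-module quotient of $(T_P\otimes V)/(\mathfrak d,g^e)$. By Nakayama's lemma, $\Lambda/s\Lambda\ne0$. Therefore $T_P/(\mathfrak m_x,g^e|_{s=0})\ne0$, and $g|_{s=0}$ is not a unit at $P$. ∎

*Proof of Theorem 8.1.* By a *family* we mean a constructible subset $Q\subseteq X\times\mathbb A^n$ whose fibres $Q_x$ are linear subspaces. Let $\mathbf G$ be the disjoint union of the Grassmannians of $\mathbb C^n$. The graph $\{(x,Q_x)\}\subseteq X\times\mathbf G$ is constructible. Let $\Gamma$ be its Zariski closure, and define the *refinement* of $Q$ by
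$$Q'_x=\bigcap_{(x,L)\in\Gamma}L\ \subseteq Q_x .$$
By Chevalley's constructibility theorem, $Q'$ is again a family. Its formation is Zariski local on $X$ and commutes with extension of algebraically closed fields. Set $Q^0_x=\ker A(x)$ and $Q^{k+1}=(Q^k)'$.

*The sequence stabilizes.* Let $X_k$ be the largest open set on which $Q^k=Q^{k+1}$. By locality, the $X_k$ increase, so they are eventually equal to some $X_\infty$. Suppose its complement $Z$ is nonempty. The generic dimension of $Q^k$ along a fixed component of $Z$ is eventually constant. For large $k$, it follows that $Q^k=Q^{k+1}$ on a nonempty open subset of $Z$. The union of this subset with $X_\infty$ is open in $X$, a contradiction.

*Solid points survive.* We show by induction on $k$ that $t(P)\in Q^k_x$ for every $\Omega$ and every solid $\Omega$-point $P$ over $x$. For $k=0$ this is the equation $At=0$.

Assume it for $k$. Let $(x,L)$ be an $\Omega$-point of the closure $\Gamma$ of the graph of $Q^k$. Choose an arc $\operatorname{Spec}\Omega[[s]]\to\Gamma_\Omega$ with closed point $(x,L)$ and generic point in the graph. In the notation of Lemma 8.2, this gives $\gamma$ and a direct summand $\mathcal L\subseteq V^n$. Its special fibre is $L$ and its geometric generic fibre is $Q^k_y$.

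Any linear form $\ell_0$ vanishing on $L$ lifts to a linear form $\ell$ over $V$ vanishing on $\mathcal L$. By the induction hypothesis over $\Omega'$, the element $g=\ell(t)$ vanishes at all solid points over $y$. Lemma 8.2 gives $\ell_0(t(P))=0$. Hence $t(P)\in L$ for every such $L$, and so $t(P)\in Q^{k+1}_x$.

*Selection.* Let $Q$ be the stable family. Then $Q_x$ is contained in every Euclidean limit of spaces $Q_{x_i}$ with $x_i\to x$. Since $\mathbf G(\mathbb C)$ is compact, $x\mapsto Q_x$ is lower semicontinuous. By rescaling vectors, so is
$$x\longmapsto\{v\in Q_x: v_1=1\}.$$
These sets are closed and convex. They are nonempty, because they contain $t(P)$ for any solid point $P$ over $x$.

Michael's theorem [Mi, Theorem 3.2″] says that a lower semicontinuous family of nonempty closed convex subsets of a Banach space, over a paracompact base, has a continuous selection. Such a selection is the required $v$. ∎

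This completes the proof of Theorem C.
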